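\documentclass[oneside,12pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remk}[thm]{Remark}
\newtheorem{ques}[thm]{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\mS}{\mathfrak S}
\newcommand{\mF}{\mathfrak F}
\newcommand{\mX}{\mathfrak X}
\newcommand{\HH}{\mathrm H}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\kh}{{\scriptstyle\mathbf H}}

\title[A finitely presented torsion-free group with fixed points]{A Finitely Presented Torsion-Free Group with Strong Fixed Point Properties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Given a finite dimensional $G$-CW-complex and a suitable system of subgroups whose fixed point sets carry its mod $p$ homology, we show by a spectral sequence argument that the fixed point set of $G$ carries it too. Combining this with an embedding procedure for groups acting on chordal graphs, we construct an infinite finitely presented torsion-free group that fixes a point of every finite dimensional contractible complex on which it acts. More generally, for every action on a finite dimensional complex with finite mod $p$ Betti numbers, the inclusion of the fixed point set is a mod $p$ homology equivalence. The group is acylindrically hyperbolic, and it belongs to Kropholler's class $\kh\mX$ only when it belongs to $\mX$.
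\end{abstract}

\maketitle

\section{Introduction}

In \cite{krop}, Kropholler used actions on finite dimensional contractible complexes to build a hierarchy $\kh\mX$ over any class of groups $\mX$. This led him to ask whether a countably infinite group can have a global fixed point in every such action. Finitely generated examples were found by Arzhantseva, Bridson, Januszkiewicz, Leary, Minasyan and \'Swi\k{a}tkowski \cite{abjlms}, using Smith theory for finite $p$-subgroups. The first torsion-free examples are due to Fournier-Facio and Sun \cite{FFS}, and Petrosyan \cite{petro} extended their fixed point theorem to complexes with finite Betti numbers.

All these groups are limits of infinite sequences of small cancellation quotients. The authors of \cite{abjlms} point out that they know of no finitely presented example, and the groups of \cite{FFS} are not finitely presentable. For actions on manifolds or CAT(0) spaces, finitely presented groups with torsion and with analogous properties appear in \cite{abjlms} and \cite{CK}. The problem we address is whether, for arbitrary finite dimensional contractible complexes, a finite presentation and the absence of torsion can be had together.

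We show that they can. One step of our argument resembles the method of Dembegioti, Petrosyan and Talelli \cite{DPT}. They work with complexes whose fixed point sets are controlled only for a given family of subgroups, and compare the two spectral sequences of a double complex. We use such a comparison to pass from a family of small subgroups to the whole group (see \ref{helly}). The following classes are suited to this.

\begin{defn}\label{defS}
For a CW-complex $X$ and a prime $p$, put
$$\beta(X)=\sum_{j\geq 0}(j+1)\dim \HH_j(X;\F_p).$$
For integers $d,b\geq 1$, let $\mS(p,d,b)$ be the class of groups $G$ such that $\HH_*(X,X^G;\F_p)=0$ for every $G$-CW-complex $X$ with $\dim X\leq d$ and $\beta(X)\leq b$.
\end{defn}

We first prove that every finitely generated, recursively presented, torsion-free group embeds, in a computable way, in a torsion-free $\mS(p,d,b)$-group (see \ref{overgroup}). We then attach infinitely many of these groups to a free group acting on a chordal graph. The result embeds in a finitely presented group, in such a way that the free group still acts with a loxodromic WPD element (see \ref{ambient}). One application of Hull's small cancellation theorem then gives

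\smallskip
\noindent\textbf{Theorem} (Theorem \ref{main}) There is an infinite, finitely presented, torsion-free, acylindrically hyperbolic group $G$ with the following property. If $p$ is a prime and $X$ is a finite dimensional $G$-CW-complex with $\HH_*(X;\F_p)$ finite dimensional, then $X^G\hookrightarrow X$ induces an isomorphism in mod $p$ homology. In particular, $G$ fixes a point of every finite dimensional contractible $G$-CW-complex.

\smallskip
Like \cite{FFS} and \cite{petro}, we consider cellular actions only, whereas \cite{abjlms} allows more general spaces. We also do not treat rational coefficients. Our construction gives no control over higher finiteness properties, which leaves

\begin{ques}
Can the group in Theorem \ref{main} be chosen of type $\mathrm F_\infty$?
\end{ques}

Lastly, we record what the theorem says about the classes $\kh\mX$ and their Bredon analogues from \cite{DPT}.

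\section{Notations and Preliminaries}

Unless other coefficients are shown, (co)homology is taken with coefficients in $\F_p$. In a $G$-CW-complex, an element that stabilizes a cell fixes it pointwise. When a $G$-CW-complex $X$ is given, we call a subgroup $H$ \emph{neutral} if $\HH_*(X,X^H)=0$. Conjugates of neutral subgroups are neutral.

The first two parts of the next lemma are the classical results of Smith and Floyd (see \cite[III.3--4]{bredon}).

\begin{lem}\label{smith}
Let $X$ be a finite dimensional $G$-CW-complex with $\beta(X)<\infty$, and let $P$ be a finite $p$-subgroup of $G$.
\begin{enumerate}[\rm(a)]
\item $\beta(X^P)\leq\beta(X)$, with equality if and only if $P$ is neutral.
\item If $A$ is a $P$-subcomplex with $\HH_*(X,A)=0$, then $\HH_*(X^P,A^P)=0$.
\item If $P$ is neutral, then so is every subgroup of $P$, and so is $NP$ for every neutral subgroup $N$ normalized by $P$.
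\item If $P$ is generated by neutral subgroups, then $P$ is neutral.
\end{enumerate}
\end{lem}
\begin{proof}
For (a) and (b), a central series reduces us to the case where $P=\langle g\rangle$ has order $p$. Put $t=1-g$, $C=C_*(X,A)$ and $F=C_*(X^P,A^P)$. For $\{\rho,\bar\rho\}=\{t,t^{p-1}\}$ there are exact sequences $0\to\bar\rho C\oplus F\to C\to\rho C\to0$. Downward induction on $n$ gives
$$\dim\HH_n(\rho C)+\sum_{i\geq n}\dim\HH_i(F)\leq\sum_{i\geq n}\dim\HH_i(C).$$
This proves (b). Taking $A=\emptyset$ and summing over $n$ gives the inequality in (a), and equality forces $t^{p-1}C$ to be acyclic. In that case $C/F$ is acyclic, since it has a filtration with quotients isomorphic to $t^{p-1}C$. The converse is clear.

For (c), apply (b) to the given subgroup of $P$ with $A=X^P$, and to $P$ with $A=X^N$.

For (d), let $Q$ be a neutral subgroup of $P$ of maximal order. If $N=N_P(Q)$ is not $P$, choose $g\in N_P(N)\setminus N$. Then $Q^g\ne Q$ normalizes $Q$, so $QQ^g$ is neutral by (c), a contradiction. Hence $Q$ is normal, and by (c) it contains every neutral subgroup of $P$.
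\end{proof}

\begin{lem}\label{closure}
The class $\mS(p,d,b)$ is closed under quotients and extensions.
\end{lem}
\begin{proof}
The case of quotients is clear. If $N\unlhd G$ is neutral, then $X^N$ is a $G/N$-CW-complex of dimension at most $d$ with $\beta(X^N)=\beta(X)$. This gives the case of extensions.
\end{proof}

A \emph{recursive presentation} has a finite or countable set of generators and a recursively enumerable set of relators. From such a presentation and a recursively enumerable list of words, one can compute a recursive presentation of the subgroup that they generate. We need Higman's embedding theorem in the following form.

\begin{thm}[{\cite[Theorem 2.2]{chiodo}}]\label{higman}
Every recursively presented torsion-free group embeds in a finitely presented torsion-free group, by a map which is computable on the generators.
\end{thm}

Recall that a loxodromic element $g$ of a group acting on a hyperbolic space is \emph{WPD} if, for a base point $v$ and each $r$, there is an $n$ such that only finitely many group elements move both $v$ and $g^nv$ by at most $r$.

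\begin{thm}[Osin, Hull]\label{hull}
Let $E$ be a finitely presented torsion-free group acting on a hyperbolic space. Let $S$ be a non-cyclic subgroup containing a loxodromic WPD element. Then $E$ has a finitely presented, torsion-free, acylindrically hyperbolic quotient onto which $S$ maps surjectively.
\end{thm}

Indeed, by \cite[Theorems 1.1 and 1.4]{osin2}, $E$ acts acylindrically on a hyperbolic Cayley graph on which $S$ is non-elementary. As $E$ is torsion-free, $S$ is suitable in the sense of \cite{hull}. Now apply \cite[Theorem 1.5]{hull} to a finite generating set of $E$. The quotient constructed there is obtained by adding one relation for each of these generators, and its elements of finite order lift to elements of the same order.

\section{Spectral sequence}

The result of this section is a variant of the homological Helly theorem used in \cite{abjlms} (compare \cite{farb}). The point is that only systems of at most $d+1$ generating subgroups are considered, and that these may be enlarged.

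Fix $N$ and $d$. Let $\mathcal P$ be the poset of subsets of $\{1,\dots,N\}$ with at most $d+1$ elements, including $\emptyset$. For $S\subseteq\{1,\dots,N\}$, put $\mathcal P^S=\{J\in\mathcal P\;|\;J\cap S\neq\emptyset\}$. We identify posets with their order complexes.

\begin{lem}\label{poset}
If $S\neq\emptyset$, then $\HH_t(\mathcal P,\mathcal P^S)=0$ for all $t\neq d+1$.
\end{lem}
\begin{proof}
The poset $\mathcal P$ has a least element, so it is contractible. The map $J\mapsto J\cap S$ deformation retracts $\mathcal P^S$ onto the face poset of the $d$-skeleton of the simplex on $S$. This skeleton has reduced homology in degree $d$ only.
\end{proof}

\begin{thm}\label{helly}
Let $X$ be a $G$-CW-complex of dimension at most $d$. Suppose that for each nonempty $J\in\mathcal P$ we have a neutral subgroup $B_J$, and that $B_J\leq B_{J'}$ whenever $J\subseteq J'$. If $B_{\{1\}},\dots,B_{\{N\}}$ generate $G$, then $G$ is neutral.
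\end{thm}
\begin{proof}
Put $B_\emptyset=1$, $X_\emptyset=X$ and $X_J=\bigcap_{j\in J}X^{B_{\{j\}}}$. Since $X^G\subseteq X^{B_J}\subseteq X_J$, there are inclusions of cochain complexes
$$C^*(X,X_J)\subseteq C^*(X,X^{B_J})\subseteq C^*(X,X^G),$$
and each of the three is a covariant functor of $J\in\mathcal P$. For such a functor $M$, consider the double complex
$$D^{s}_{t}(M)=\bigoplus_{J_0\subsetneq\dots\subsetneq J_t}M^s(J_0).$$
Its differentials are that of $M$ and the alternating sum of face maps, and its total degree is $s-t$. Let $\mathcal A\subseteq\mathcal B\subseteq\mathcal C$ be the three total complexes.

Computing first in the $s$-direction shows that $\HH^*(\mathcal B)=0$, because every $B_J$ is neutral. Computing first in the $t$-direction shows that $\HH^*(\mathcal C)\cong\HH^*(X,X^G)$, because $\mathcal P$ is contractible.

For a cell $\sigma$, let $S(\sigma)$ be the set of those $j$ for which $B_{\{j\}}$ does not fix $\sigma$. It is nonempty exactly when $\sigma$ is not in $X^G$, and $\sigma$ lies outside $X_J$ exactly when $J\in\mathcal P^{S(\sigma)}$. Computing first in the $t$-direction therefore gives a spectral sequence
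$$\mathrm E_1^{s,-t}=\prod_{\substack{\dim\sigma=s\\ \sigma\not\subseteq X^G}}\HH_t(\mathcal P,\mathcal P^{S(\sigma)})\Longrightarrow\HH^{s-t}(\mathcal C/\mathcal A).$$
By Lemma \ref{poset}, the nonzero terms have $t=d+1$ and $s\leq d$. So for $n\geq0$ we have $\HH^n(\mathcal C/\mathcal A)=0$, and $\HH^n(\mathcal A)\to\HH^n(\mathcal C)$ is onto. This map factors through $\HH^n(\mathcal B)=0$. Hence $\HH^n(X,X^G)=0$ for all $n\geq 0$.
\end{proof}

\section{Applications}

We now obtain two sources of $\mS(p,d,b)$-groups. The first uses the isotropy spectral sequence \cite[VII.7]{brown}, and is the kind of argument found in \cite{FFS} and \cite{petro}.

\begin{prop}\label{monster}
Let $K$ be a finitely generated torsion-free group whose proper subgroups are locally cyclic. Suppose that $\HH_m(K)\neq0$ and that $\HH_j(K)=0$ for $j>m$, where $m\geq d+2$. Then $K\in\mS(p,d,b)$ for every $b$.
\end{prop}
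\begin{proof}
A proper subgroup of finite index would be cyclic, and then $K$ would be cyclic, contrary to $\HH_m(K)\neq 0$. So $K$ has no nontrivial finite quotients, and being finitely generated it is perfect.

Let $X$ be a $K$-CW-complex with $\dim X\leq d$ and $\beta(X)<\infty$. The group $K$ acts trivially on the finite group $\HH_*(X)$ and on $\HH_*(X^K)$. It therefore acts on $\HH_*(X,X^K)$ through an abelian quotient, that is, trivially.

The stabilizer of a cell outside $X^K$ has no homology above degree $1$. By the isotropy spectral sequence, the equivariant homology $\HH^K_j(X,X^K)$ vanishes for $j>d+1$. There is also a spectral sequence
$$\mathrm E^2_{s,t}=\HH_s(K)\otimes\HH_t(X,X^K)\Longrightarrow\HH^K_{s+t}(X,X^K).$$
If $t$ is maximal with $\HH_t(X,X^K)\neq0$, then $\mathrm E^2_{m,t}$ is nonzero and survives, which is impossible. So $K$ is neutral.
\end{proof}

The second source needs a rank estimate in the spirit of Mann and Su \cite{MS}. Put
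$$c=c(d,b)=2b^2(b+d+1).$$

\begin{lem}\label{rank}
Let an elementary abelian $p$-group $E$ act on a CW-complex $X$ with $\dim X\leq d$ and $\beta(X)\leq b$. Then $E$ has a neutral subgroup of index at most $p^c$.
\end{lem}
\begin{proof}
If $E$ is not neutral, let $H$ be a subgroup which is maximal subject to $\beta(X^H)>\beta(X^E)$. We claim that $E/H$ has rank at most $2b(b+d+1)$. Granting this, replace $E$ by $H$ and repeat. By Lemma \ref{smith}(a), we reach a neutral subgroup in at most $b$ steps.

Let $Y$ be the union of the complexes $X^{H'}$ with $H<H'\leq E$. These complexes are closed under intersection, and $\HH_*(X^{H'},X^E)=0$ by maximality and Lemma \ref{smith}(a). So $\HH_*(Y,X^E)=0$ by the Mayer--Vietoris sequence. Consequently
$$W_*=\HH_*(X^H,Y)\cong\HH_*(X^H,X^E)$$
is nonzero and has total dimension at most $2b$. The kernel $E'$ of the action of $E/H$ on $W_*$ has index at most $p^{2b^2}$. Let $r$ be its rank. We may assume $r\geq 1$.

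The group $E'$ permutes the cells of $X^H$ outside $Y$ freely. So the spectral sequence with $\mathrm E^2_{s,t}=\HH_s(E')\otimes W_t$ converges to zero in total degrees above $d$. Let $t$ be minimal with $W_t\neq0$. No nonzero differential enters the position $(d+1,t)$, and those leaving it land in columns $s\leq d-1$. Since $\dim\HH_s(E')=\binom{r+s-1}{s}$ is non-decreasing in $s$, we obtain
$$\binom{r+d}{d+1}\leq 2b\binom{r+d-2}{d-1}.$$
Hence $r^2\leq 2b\,d(d+1)$, so $r\leq2b(d+1)$. The claim follows.
\end{proof}

Helly arguments with root subgroups of finite linear groups are well known (see the discussion in \cite{LN}). We apply one to a wreath product.

\begin{cor}\label{wreath}
Let $H$ be generated by subgroups $M_0,\dots,M_r\in\mS(p,d,b)$. Let $q>r+1$ be a power of $p$, let $n=c+2$, and put $L=\SL_n(\F_q)$ and $\mathcal V=\F_q^n\setminus\{0\}$. Then $H^{\mathcal V}\rtimes L\in\mS(p,d,b)$.
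\end{cor}
\begin{proof}
Let this group act on $X$, where $\dim X\leq d$ and $\beta(X)\leq b$. The unitriangular matrices whose off-diagonal entries are confined to the first row form an elementary abelian group of rank greater than $c$. By Lemmas \ref{rank} and \ref{smith}(c), one of its nontrivial elements generates a neutral subgroup. This element is a transvection, and all transvections are conjugate in $L$. By Lemma \ref{smith}(d), every $p$-subgroup of $L$ generated by transvections is neutral.

For $i\in\Z/n$, let $T_i\leq L$ consist of the maps which add a multiple of the $i$-th coordinate to the $(i+1)$-st. Choose distinct nonzero scalars $\lambda_0,\dots,\lambda_r$, and put $\omega_s=(\lambda_s,\dots,\lambda_s)\in\mathcal V$. For $\omega\in\mathcal V$, let $M_s[\omega]$ be the copy of $M_s$ in the factor indexed by $\omega$. For a nonempty $J\subseteq\Z/n$ with $|J|\leq d+1$, define
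$$U_J=\langle T_i\;|\;i\in J\rangle,\qquad B_J=\langle U_J,M_0[\omega_0],\dots,M_r[\omega_r]\rangle.$$

Since $n>d+1$, there is some $i\notin J$. The group $U_J$ is unitriangular for the ordering $i+1,i+2,\dots,i$ of the coordinates, and it preserves the $(i+1)$-st coordinate. So $U_J$ is a neutral $p$-group, and the vectors $\omega_s$ lie in distinct $U_J$-orbits. It follows that
$$B_J=\Big(\prod_{s=0}^r\ \prod_{\omega\in U_J\omega_s}M_s[\omega]\Big)\rtimes U_J.$$
The finite product is neutral by Lemma \ref{closure}, so $B_J$ is neutral by Lemma \ref{smith}(c).

The groups $T_i$ generate $L$, which is transitive on $\mathcal V$. Hence the groups $B_{\{i\}}$ generate $H^{\mathcal V}\rtimes L$, and Theorem \ref{helly} applies.
\end{proof}

\section{Torsion-free $\mS(p,d,b)$-groups}

To remove the torsion from Corollary \ref{wreath}, we need recursively presented groups as in Proposition \ref{monster}, together with certain finite extensions of them. We follow the limit construction of Ol'shanskii \cite{ol}, with the homological control introduced in \cite{FFS}, and make it effective. The next lemma is a form of the inductive step of \cite{FFS}. We include a proof of the version that we need.

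\begin{lem}\label{step}
Let $G$ be a torsion-free hyperbolic group, $S$ a non-cyclic subgroup, and $x\in G$. Let a finite subset of $G$ be given. Then there is $w\in S$ such that the quotient $\bar G=G/\langle\!\langle xw\rangle\!\rangle$ has the following properties.
\begin{enumerate}[\rm(a)]
\item $\bar G$ is torsion-free and hyperbolic, and the finite subset injects into it.
\item $\HH_j(G;A)\to\HH_j(\bar G;A)$ is an isomorphism for all $j\geq3$ and all $\bar G$-modules $A$.
\end{enumerate}
\end{lem}
\begin{proof}
We may assume $x\notin S$. By \cite[Theorem C]{kap}, every non-cyclic subgroup of $G$ contains a free subgroup of rank two which is malnormal and quasiconvex in $G$. Choose such a subgroup $\Phi=\langle u,v\rangle$ properly contained in $S$, and an element $x'\in S\setminus\Phi$. Let $Y$ be a finite symmetric generating set of $G$ containing $x$ and $x'$. By \cite[Theorem 7.11]{bow}, $G$ is hyperbolic relative to $\Phi$.

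We work in the Cayley graph of $G$ with respect to $Y\sqcup\Phi$. Given a finite set $\Phi_0\subset\Phi$, call a path \emph{admissible} if its label alternates between letters of $\{x,x'\}^{\pm1}$ and letters of $\Phi\setminus\Phi_0$. By \cite[Proposition 4.14 and Lemma 4.21]{DGO}, we can choose $\Phi_0$, symmetric and containing $1$, so that the following hold.
\begin{enumerate}[(i)]
\item Admissible paths are $(4,1)$-quasigeodesics.
\item Suppose that two admissible paths have initial points within $\epsilon$ and terminal points within $\epsilon$, and that the first is long enough in terms of $\epsilon$. Then three consecutive $\Phi$-edges of the first lie, in order, in the same left cosets of $\Phi$ as three consecutive $\Phi$-edges of the second.
\item If $y\alpha=\alpha'y'$ with $y,y'\in\{x,x'\}^{\pm1}$ and $\alpha,\alpha'\in\Phi$, then $\alpha,\alpha'\in\Phi_0$.
\end{enumerate}

Let $M$ be more than twice the length in $u,v$ of every element of $\Phi_0$, and put $\theta_k=v^{kM}u^{kM}$ for $1\leq k\leq6$. For $k\neq l$ we have $\theta_k^{-1}\theta_l=u^{-kM}v^{(l-k)M}u^{lM}$. Comparing syllables shows that if $k\ne l$, $k'\ne l'$ and $\alpha,\alpha'\in\Phi_0$, then
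\begin{equation}\label{rigid}
\theta_k^{-1}\theta_l=\alpha\,\theta_{k'}^{-1}\theta_{l'}\,\alpha'\quad\Longrightarrow\quad\alpha=\alpha'=1,\ k=k',\ l=l'.
\end{equation}
Let $\Psi$ be the subgroup generated by
$$c_1=\theta_1x\theta_4^{-1},\qquad c_2=\theta_2x'\theta_5^{-1},\qquad c_3=\theta_3x'\theta_6^{-1}.$$
A reduced word of length $\ell\geq 1$ in the $c_i$ gives an admissible path of length $2\ell+1$, whose interior $\Phi$-edges have labels $\theta_k^{-1}\theta_l$ with $k\neq l$. By (i), $\Psi$ is free on the $c_i$ and undistorted in $G$, hence quasiconvex.

We claim that $\Psi$ is malnormal. Suppose $h\psi h^{-1}=\psi'$ with $\psi,\psi'\in\Psi\setminus\{1\}$. For large $n$, apply (ii) to the admissible paths from $h$ to $h\psi^n$ and from $1$ to $\psi'^n$. The middle edges of the two triples are interior edges, and by (iii) their corresponding endpoints differ by elements of $\Phi_0$. By \eqref{rigid}, they are the same edge. Let $g$ be its initial vertex and $\theta_k^{-1}\theta_l$ its label. Then $g\theta_k^{-1}$ lies in both $h\Psi$ and $\Psi$, so $h\in\Psi$.

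Thus $G$ is hyperbolic relative to $\Psi$. For $W\in\langle c_2,c_3\rangle$, let $N$ be the kernel of the retraction $\Psi\to\langle c_2,c_3\rangle$ which sends $c_1$ to $W$. Since a free group of rank two satisfies no nontrivial mixed identity, we can choose $W$ so that $N$ avoids any given finite subset of $\Psi\setminus\{1\}$. Put $\bar G=G/\langle\!\langle N\rangle\!\rangle$. The subgroup $\langle\!\langle N\rangle\!\rangle$ is the normal closure of $c_1W^{-1}$, which is conjugate to an element of $xS$.

For a suitable such $W$, the Dehn filling theorem \cite[Theorem 1.1 and Corollary 1.2]{osin1} shows that $\bar G$ is hyperbolic, and that $\Psi/N$ and the given finite set inject into it. Moreover, by \cite[Theorem 2.5]{sun}, $\langle\!\langle N\rangle\!\rangle$ is the free product of conjugates of $N$ indexed by a transversal of $\Psi\langle\!\langle N\rangle\!\rangle$ in $G$.

As in \cite{PS}, attach to a finite dimensional $K(G,1)$ the mapping cylinder of a map of graphs $K(\Psi,1)\to K(\Psi/N,1)$. The resulting complex has fundamental group $\bar G$. Its universal cover is obtained from a $K(\langle\!\langle N\rangle\!\rangle,1)$ by attaching a contractible complex along one $K(N,1)$ for each free factor, so it is acyclic. Hence a finite dimensional $K(\bar G,1)$ arises from a $K(G,1)$ by adding cells of dimension at most two. This gives (b), and shows that $\bar G$ is torsion-free.
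\end{proof}

\begin{prop}\label{effective}
There is an algorithm which takes a prime $p$, an integer $d\geq1$ and a finite group $L$, and produces a recursive presentation, on finitely many generators, of a torsion-free group $\widehat L$. It also produces an epimorphism $\widehat L\to L$ and a nontrivial element $z$ of its kernel $K$. This kernel lies in $\mS(p,d,b)$ for every $b$.
\end{prop}
\begin{proof}
Put $m=d+2$. We use the following facts. Hyperbolicity of a finitely presented group is semi-decidable, and in the positive case one obtains a hyperbolicity constant and a solution of the word problem \cite{pap}. One can then decide whether the group is torsion-free, since every finite subgroup is conjugate into a ball of computable radius \cite[III.$\Gamma$.3.2]{BH}. If it is torsion-free, a Rips complex of computable parameter gives a finite classifying space. So one can compute the homology of its finite index subgroups, and the maps induced on homology by homomorphisms between such groups.

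First search for a torsion-free hyperbolic group $G_0$, an epimorphism $G_0\to L$ with kernel $K_0$, and an element $1\neq z\in K_0$, such that $\HH_m(K_0)\neq0$ and $\HH_j(K_0)=0$ for $j>m$. The search ends, as we can take the free product of a free group and the fundamental group of a closed orientable hyperbolic $m$-manifold. Fix a finite generating set of $K_0$.

Call a quotient of $G_0$ by finitely many relators from $K_0$ a \emph{stage} if it is torsion-free and hyperbolic, $z$ is nontrivial in it, and the image $K'$ of $K_0$ satisfies
$$\HH_m(K_0)\hookrightarrow\HH_m(K'),\qquad\HH_j(K')=0\ \text{ for } j>m.$$
Being a stage is semi-decidable.

Enumerate the pairs $(f_i,f_i')$, $i\geq 0$, of elements of $K_0$. Suppose that the stage $G_i$ has been constructed, and let $K_i$ be the image of $K_0$ in it. If $f_i$ and $f_i'$ commute in $G_i$, put $G_{i+1}=G_i$. Otherwise, search for a stage $G_{i+1}$ obtained by adding relators to $G_i$, in which each generator of $K_0$ equals a word in $f_i,f_i'$. Such a stage exists. To see this, apply Lemma \ref{step} once for each generator $x$ of $K_0$, with $S=\langle f_i,f_i'\rangle$, keeping $z$ and $[f_i,f_i']$ nontrivial. The new relators lie in $K_i$, and the homological conditions persist because $\HH_j(K_i)=\HH_j(G_i;\F_p[L])$.

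Let $\widehat L=\varinjlim G_i$ and $K=\varinjlim K_i$. Then $\widehat L$ is torsion-free and recursively presented, and $z\neq1$. Any two elements of $K$ either generate $K$ or commute in some $G_i$, and in the second case they generate a cyclic group. So the proper subgroups of $K$ are locally cyclic. Since homology commutes with direct limits, Proposition \ref{monster} applies.
\end{proof}

\begin{thm}\label{overgroup}
Let $D$ be a torsion-free group given by a recursive presentation on finitely many generators. Then $D$ embeds in a finitely generated torsion-free group $\Sigma\in\mS(p,d,b)$. A recursive presentation of $\Sigma$, and the embedding, can be computed from $p,d,b$ and the presentation of $D$.
\end{thm}
\begin{proof}
Let $h_1,\dots,h_r$ be the generators of $D$, and put $h_0=1$. Choose $q$, $L$ and $\mathcal V$ as in Corollary \ref{wreath}, and then $\widehat L$, $K$ and $z$ by Proposition \ref{effective}.

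The elements $h_st$, $0\leq s\leq r$, generate $D*\langle t\rangle$ and have infinite order. For each $s$, amalgamate a copy $M_s$ of $K$ by identifying $z$ with $h_st$. The resulting group $H$ is torsion-free, contains $D$, and is generated by $M_0,\dots,M_r$. Define
$$\Sigma=H^{\mathcal V}\rtimes\widehat L,$$
where $\widehat L$ permutes $\mathcal V$ through $L$. This group is finitely generated and torsion-free, and it contains $D$ in any one factor of $H^{\mathcal V}$. The subgroup $K\leq\widehat L$ is normal in $\Sigma$, with quotient $H^{\mathcal V}\rtimes L$. So $\Sigma\in\mS(p,d,b)$ by Corollary \ref{wreath} and Lemma \ref{closure}. Every step is effective.
\end{proof}

\section{Finiteness Properties}

All graphs in this section are simplicial. A \emph{clique} is a set of pairwise adjacent vertices, possibly infinite. A graph is \emph{chordal} if every embedded cycle of length at least four has a chord. Filling in the triangles of a connected chordal graph gives a simply connected complex, by induction on the length of a cycle. Connected chordal graphs are also hyperbolic, with a universal constant \cite{BKM}. This holds for infinite graphs too, since any four vertices lie, together with geodesics joining them, in a finite full subgraph.

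A \emph{retraction} onto a subgraph is a map of vertices which is the identity on the subgraph and does not increase distances.

\begin{lem}\label{glue}
Let $G$ act on a connected chordal graph $\Gamma$, and let $\sigma$ be a nonempty clique. Let $B$ be a group acting on the set $\sigma$. Let $C$ be a common subgroup of $G$ and $B$ which preserves $\sigma$ and whose two actions on $\sigma$ agree. Then $G'=G*_CB$ acts on a connected chordal graph $\Gamma'$, containing $\Gamma$ as a full subgraph and extending both actions, such that:
\begin{enumerate}[\rm(a)]
\item every finite clique of $\Gamma'$ lies in a translate of $\Gamma$;
\item there is a retraction $\rho:\Gamma'\to\Gamma$ such that, for each $h\in G'\setminus G$, the set $\rho(h\Gamma)$ lies in a $G$-translate of $\sigma$;
\item if $\sigma$ is finite, its setwise stabilizer in $G'$ is generated by $B$ and its setwise stabilizer in $G$.
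\end{enumerate}
\end{lem}
\begin{proof}
Let $\Gamma'$ be the quotient of $G'\times\Gamma$ by the identifications
\begin{equation}\label{ident}
(hg,x)\sim(h,gx)\ \ (g\in G,\ x\in\Gamma),\qquad(ha,x)\sim(h,ax)\ \ (a\in B,\ x\in\sigma).
\end{equation}
This is a tree of graphs over the Bass--Serre tree of $G'$. Over each vertex $hG$ lies a copy $h\Gamma$ of $\Gamma$. Over each vertex $hB$ and each edge $hC$ lies the clique $h\sigma$. Every edge of the tree divides $\Gamma'$ into two subgraphs which meet exactly in the corresponding clique.

It follows that each copy of $\Gamma$ is embedded as a full subgraph. Neither a clique nor a chordless cycle can have vertices strictly on both sides of a separating clique. So every finite clique and every chordless cycle lies in one copy of $\Gamma$. This gives (a) and chordality.

Each edge $gC$ at the vertex $G$ cuts off a branch of $\Gamma'$ which meets $\Gamma$ in $g\sigma$. Send all vertices of this branch outside $g\sigma$ to one chosen vertex of $g\sigma$. This defines $\rho$ as in (b).

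For (c), suppose $h\sigma=\sigma$, and write $h=g_0a_1g_1\cdots a_ng_n$ in reduced form, with $g_i\in G$ and $a_i\in B$. Since $\sigma\subseteq\Gamma\cap h\Gamma$, the clique $\sigma$ lies in each of the cliques $g_0\sigma$, $g_0a_1g_1\sigma,\dots$ along the path from $G$ to $hG$. As $\sigma$ is finite, it equals each of them. By induction, every $g_i$ preserves $\sigma$.
\end{proof}

Next we describe the action from which we start. Let $R$ be the free group on $y_1,e_1,e_2,\dots$, and define $y_{i+1}=e_i^{-1}y_i$. For each $N\geq0$, the set
$$\mathcal E_N=\{y_{N+1},e_1,e_2,\dots\}$$
is a basis of $R$, and $y_1=e_1\cdots e_Ny_{N+1}$. For $i\geq1$, the subgroup $R_i=\langle\mathcal E_N\setminus\{e_i\}\rangle$ is the same for all $N\geq i$.

Let $\Gamma_0$ be the graph whose vertices are the left cosets of the groups $R_i$, two cosets being adjacent when they intersect. Write $v_i$ for the vertex $R_i$, and let $\Omega$ be the clique $\{v_1,v_2,\dots\}$.

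\begin{lem}\label{base}
The graph $\Gamma_0$ is connected and chordal, and each of its finite cliques is a translate of a subset of $\Omega$. The element $g=y_1$ satisfies $\operatorname{dist}(v_1,g^nv_1)\geq |n|$. If $n>2r+2$, only finitely many elements of $R$ move both $v_1$ and $g^nv_1$ by at most $r$.
\end{lem}
\begin{proof}
The graph is connected because $R_1$ and $R_2$ generate $R$. Let $\mathcal T_N$ be the Cayley tree of $R$ for the basis $\mathcal E_N$. Any finitely many vertices of $\Gamma_0$ span subtrees of $\mathcal T_N$ once $N$ is large. Intersection graphs of subtrees are chordal, and finitely many pairwise intersecting subtrees have a common vertex. This proves the first assertion.

In $\mathcal T_N$, the segment $I=[1,g^n]$, $n\geq 1$, consists of $n$ periods of $N+1$ edges with distinct labels. A coset of $R_i$ with $i\leq N$ spans no edge labelled $e_i$, so it contains at most $N$ edges of $I$. Hence, for large $N$, the cosets along a path of length at most $r$ in $\Gamma_0$ cover a subtree which contains at most $N(r+1)$ edges of $I$. For a path of length $r$ from $v_1$ to $g^nv_1$, this gives $n(N+1)\leq N(r+1)$, so $r\geq n$.

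Now let $n>2r+2$, and let $h$ move both $v_1$ and $g^nv_1$ by at most $r$. For large $N$ we get subtrees $Y\ni1,h$ and $Y'\ni g^n,hg^n$, each containing at most $N(r+1)$ edges of $I$. Some edge of $I$ lies in neither. It separates $Y$ from $Y'$, so it also lies in $hI$. Two edges of $I$ with the same label differ by a power of $g$, and $R$ acts freely on the edges of $\mathcal T_N$. Hence $h=g^k$ for some $k$, and $|k|\leq r$.
\end{proof}

\begin{thm}\label{ambient}
There is a finitely presented torsion-free group $E$, acting on a hyperbolic graph, with a free subgroup $S$ of rank two such that:
\begin{enumerate}[\rm(a)]
\item $S$ contains a loxodromic WPD element for the action of $E$;
\item for all $p,d,b$, there are subgroups $\Sigma_J\in\mS(p,d,b)$ of $E$, indexed by the nonempty proper subsets $J$ of $\{1,\dots,d+2\}$, with $\Sigma_J\leq\Sigma_{J'}$ for $J\subseteq J'$ and $S\leq\langle\Sigma_{\{1\}},\dots,\Sigma_{\{d+2\}}\rangle$.
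\end{enumerate}
\end{thm}
\begin{proof}
Put $S=\langle y_1,e_1\rangle\leq R$. Starting from the action of $R$ on $\Gamma_0$, we apply Lemma \ref{glue} repeatedly, always with $B$ torsion-free and $\sigma\subseteq\Omega$. The following properties are preserved by each application, and also by ascending unions.
\begin{enumerate}[(1)]
\item The group is torsion-free, and the graph is connected and chordal.
\item Every finite clique is a translate of a subset of $\Omega$.
\item There is a retraction $\rho$ onto $\Gamma_0$ such that $\rho(h\Gamma_0)$ is a clique for every $h\notin R$.
\end{enumerate}
For (3), one composes the retractions given by Lemma \ref{glue}(b).

\smallskip
\emph{Step 1.} Take $\sigma=\Omega$ and $C=1$. Let $B$ be the free group on $t_1,t_2,\dots$, where $t_i$ acts on $\Omega$ as the transposition of $v_i$ and $v_{i+1}$. By (2), from now on there is one orbit of vertices, one of edges and one of triangles.

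\smallskip
\emph{Step 2.} Given $p,d,b$, put $N=d+2$ and
$$a_1=e_1,\ \dots,\ a_{N-1}=e_{N-1},\quad a_N=y_N.$$
Then $S\leq\langle a_1,\dots,a_N\rangle$, and $a_j$ fixes $v_i$ whenever $i\leq N$ and $i\neq j$. For a nonempty proper subset $J$ of $\{1,\dots,N\}$, let $\sigma_J=\{v_i\;|\;i\leq N,\ i\notin J\}$.

List all quadruples $(p,d,b,J)$ computably, so that for fixed $p,d,b$ each $J$ comes after its proper subsets. Treat them in turn. When we reach $(p,d,b,J)$, the groups $\Sigma_{J'}$ with $\emptyset\neq J'\subsetneq J$ have been attached, and each fixes $\sigma_{J'}\supseteq\sigma_J$ pointwise. Let $D$ be the subgroup generated by these groups and by the $a_j$ with $j\in J$. It is finitely generated and torsion-free, it fixes $\sigma_J$ pointwise, and we can compute a recursive presentation for it.

Embed $D$ in $\Sigma_J\in\mS(p,d,b)$ by Theorem \ref{overgroup}. Apply Lemma \ref{glue} with $\sigma=\sigma_J$, $C=D$ and $B=\Sigma_J$ acting trivially. Let $E_1$ be the union of the resulting groups. It is recursively presented and satisfies (b).

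Every vertex of its graph has the form $hv_i$. The relation $hv_i=h'v_j$ is generated by the equations $av_i=v_i$ for $a\in R_i$, together with the second identifications in \eqref{ident}. So it is recursively enumerable. In particular, the words fixing a given finite subset of $\Omega$ pointwise form a recursively enumerable set.

\smallskip
\emph{Step 3.} Let $\varepsilon$ be the edge $\{v_1,v_2\}$, and let $C$ be its pointwise stabilizer in $E_1$. By Theorem \ref{higman}, $C$ embeds computably in a finitely presented torsion-free group $B$. Apply Lemma \ref{glue} with $\sigma=\varepsilon$ and $B$ acting trivially, and call the result $E_2$.

The group $C$ has index at most two in the setwise stabilizer of $\varepsilon$ in $E_1$. So, by Lemma \ref{glue}(c), the setwise stabilizer of $\varepsilon$ in $E_2$ is finitely generated. As before, $E_2$ is recursively presented, and the words fixing $v_1$ form a recursively enumerable set.

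\smallskip
\emph{Step 4.} Embed the stabilizer $C$ of $v_1$ in $E_2$ in a finitely presented torsion-free group $B$. Apply Lemma \ref{glue} with $\sigma=\{v_1\}$. Let $E$ and $\Gamma$ be the resulting group and graph.

By Lemma \ref{glue}(c), the stabilizer of $v_1$ in $E$ is $B$. By Lemma \ref{glue}(b), an element of $E\setminus E_2$ cannot preserve $\varepsilon$, so the stabilizer of $\varepsilon$ has not changed. Fill in the triangles of $\Gamma$. Then $E$ acts on a simply connected $2$-complex with finitely many orbits of cells, finitely presented vertex stabilizers and finitely generated edge stabilizers. By \cite[Theorem 4]{brown2}, $E$ is finitely presented.

\smallskip
It remains to prove (a). The graph $\Gamma$ is hyperbolic by (1), and $\Gamma_0$ is isometrically embedded in it by (3). So $g=y_1\in S$ is loxodromic by Lemma \ref{base}. Let $n>2r+2$, and let $h\in E$ move both $v_1$ and $g^nv_1$ by at most $r$. Then $\rho(hv_1)$ and $\rho(hg^nv_1)$ are within $r$ of $v_1$ and $g^nv_1$ respectively, so they are at distance at least $n-2r>1$. By (3), $h$ lies in $R$. By Lemma \ref{base}, there are only finitely many such $h$.
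\end{proof}

\section{Applications for hierarchically defined classes}

We can now prove the main theorem and draw its consequences.

\begin{thm}\label{main}
There is an infinite, finitely presented, torsion-free, acylindrically hyperbolic group $G$ which belongs to $\mS(p,d,b)$ for all $p$, $d$ and $b$.
\end{thm}
\begin{proof}
Take $E$ and $S$ from Theorem \ref{ambient}, and let $G$ be the quotient of $E$ given by Theorem \ref{hull}. Being acylindrically hyperbolic, $G$ is infinite.

Fix $p,d,b$, and let $X$ be a $G$-CW-complex with $\dim X\leq d$ and $\beta(X)\leq b$. Let $B_J$ be the image of $\Sigma_J$ in $G$. By Lemma \ref{closure}, each $B_J$ is neutral. Since $S$ maps onto $G$, the groups $B_{\{1\}},\dots,B_{\{d+2\}}$ generate $G$. By Theorem \ref{helly}, $G$ is neutral.
\end{proof}

\begin{cor}\label{fix}
The group $G$ fixes a point of every nonempty finite dimensional $G$-CW-complex with finitely generated homology. This applies, for instance, to complexes which are contractible or homotopy equivalent to a closed manifold.
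\end{cor}
\begin{proof}
For any prime $p$, we have $\HH_0(X^G)\cong\HH_0(X)\neq0$.
\end{proof}

For a nonempty subgroup closed class $\mF$, the class $\kh^{\mF}\mX$ of \cite{DPT} is defined like $\kh\mX$, but using only complexes in which all $\mF$-subgroups have contractible fixed point sets. When $\mF$ contains only the trivial group, it is $\kh\mX$.

\begin{cor}
For every class of groups $\mX$, the finitely presented torsion-free group $G$ belongs to $\kh^{\mF}\mX$ if and only if it belongs to $\mX$.
\end{cor}
\begin{proof}
Suppose that $G$ first appears at a level $\alpha>0$ of the hierarchy. Then it acts on a finite dimensional contractible complex with all stabilizers at lower levels. By Corollary \ref{fix}, $G$ is one of these stabilizers, a contradiction.
\end{proof}

\begin{remk}
A finitely generated group that is hyperbolic relative to a proper finitely generated subgroup, and is non-elementary, acts without a global fixed point on a finite dimensional contractible relative Rips complex (see the account in \cite[Section 3]{JKL}). Theorem \ref{main} shows that this has no analogue for acylindrically hyperbolic groups, even finitely presented torsion-free ones.
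\end{remk}

\end{document}
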